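\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\sC}{\mathsf C}
\newcommand{\sa}{\mathsf a}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Growth of Sobolev norms on harmonic waveguides]{On growth of Sobolev norms for the cubic defocusing nonlinear Schr\"odinger equation on harmonic waveguides}
\author{Claude}
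\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cubic defocusing nonlinear Schr\"odinger equation on $\R^2$ or $\R^3$, with a harmonic trap in all directions but one, has solutions whose high Sobolev norms tend to infinity at a polynomial rate. The data are smooth and can be arbitrarily small, the lower bound holds at all large times, and its exponent is linear in the Sobolev index. We first show that, in the resonant system, a chain of displaced ground states can lift a weak passing wave to a high energy level. We then approximate large-scale profiles by this system with polynomial dependence on the level, and add up infinitely many decoupled profiles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the cubic nonlinear Schr\"odinger equation with a harmonic trap acting in every direction except one:
\begin{equation}\label{nls}
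\begin{cases}
i\partial_tu+\Delta_{x,y}u-|y|^2u=|u|^2u,\\
u(0)=u_0,
\end{cases}
\end{equation}
where $(x,y)\in\R\times\R^d$, $d\in\{1,2\}$, and $u$ is complex valued. The flow preserves
\begin{align*}
\text{the mass: }&\quad \int_{\R^{1+d}}|u|^2\,\mathrm dx\mathrm dy,\\
\text{the energy: }&\quad \int_{\R^{1+d}}\frac12|\nabla u|^2+\frac12|y|^2|u|^2+\frac14|u|^4\,\mathrm dx\mathrm dy.
\end{align*}
For $d=2$, \eqref{nls} is the Gross--Pitaevskii equation for a condensate in a cigar-shaped trap. For $d=1$, it models a beam in a planar graded-index guide. It belongs to the family
\begin{equation}\label{family}
i\partial_tu+\Delta_{\R^n}u-Hu=|u|^2u,
\end{equation}
in which $H$ acts in the variable $y$ and has discrete spectrum. The choice $H=-\Delta_{\T^m}$ gives the waveguide manifolds $\R^n\times\T^m$. For \eqref{nls} we have $n=1$ and $H=-\Delta_y+|y|^2$. The natural Sobolev spaces are then
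\[
\cH^s=\big\{u:\ \|u\|_{\cH^s}=\|u\|_{H^s(\R^{1+d})}+\||y|^su\|_{L^2}<\infty\big\},\qquad \cH^\infty=\bigcap_{s\ge0}\cH^s .
\]

The conservation laws bound the $\cH^1$ norm, and we ask what happens to higher norms. Linear solutions of \eqref{family} decay like $t^{-n/2}$. For $n\ge2$ one therefore expects scattering and bounded norms. For $n=1$ the resonant interactions between the modes of $H$ never die out, so energy may keep moving to small scales. For small localized data these interactions act on the time scale $\log t$, which suggests very slow growth. We will see that data which are spread out in $x$ can behave quite differently.

The question goes back to J. Bourgain. After the polynomial upper bounds on tori \cite{B96,St}, he asked whether the cubic defocusing equation has unbounded orbits in $H^s$, $s>1$, and conjectured that any growth is subpolynomial \cite{B00}. On $\T^2$, J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao \cite{CKSTT} obtained growth by an arbitrary finite factor, and M. Guardia and V. Kaloshin \cite{GK} estimated the time that it takes. A recent preprint of X. Chen \cite{Chen} constructs infinite cascades on the square torus. On $\R\times\T^2$, Z. Hani, B. Pausader, N. Tzvetkov and N. Visciglia \cite{HPTV} proved modified scattering to the resonant system. They deduced that, for each integer $s\ge30$, some solution satisfies $\|u(t_k)\|_{H^s}\gtrsim\exp(c(\log\log t_k)^{1/2})$ along a sequence $t_k\to\infty$. The constructions in \cite{CKSTT,GK,HPTV} use rectangles in the lattice $\mathbb Z^2$.

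Less is known for harmonic traps. Z. Hani and L. Thomann \cite{HT} proved modified scattering for small localized solutions of \eqref{nls}. The resonant systems that arise were studied in \cite{GHT,Fe}. Polynomial upper bounds were proved by F. Planchon, N. Tzvetkov and N. Visciglia \cite{PTV} for the full trap on $\R^2$, and by M. Deng, X. Su and J. Zheng \cite{DSZ} for \eqref{nls} with $d=1$. Growth has been obtained after adding a time-dependent perturbation, both for linear equations \cite{De,Ma,FR} and for the cubic equation \cite{Cha}. It has also been obtained for coupled lowest Landau level equations \cite{ST}. To our knowledge, no unbounded orbit was known for \eqref{nls} itself. Table \ref{table} collects the results closest to ours.

\begin{table}[h]
\begin{center}\small
\begin{tabular}{|l|l|}
\hline Setting & Results\\
\hline $\T^2$ & finite growth \cite{CKSTT,GK}; infinite cascades \cite{Chen}\\
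\hline $\R\times\T^2$ & growth $\exp(c(\log\log t)^{1/2})$ along a sequence \cite{HPTV}\\
\hline $\R^2$, full trap & upper bounds \cite{PTV}; growth with an added potential \cite{Cha}\\
\hline equation \eqref{nls} & modified scattering \cite{HT}; upper bounds for $d=1$ \cite{DSZ}\\
\hline
\end{tabular}
\end{center}
\caption{Earlier results for the cubic defocusing equation.}\label{table}
\end{table}

Our main theorem gives polynomial growth for \eqref{nls}, without any forcing.

\begin{theorem}[Polynomial growth from smooth data]\label{main}
Let $d\in\{1,2\}$. There is an absolute constant $c>0$ with the following property. For any $f\in\cH^\infty$, $r\ge0$ and $\eta>0$, there exist $u_0\in\cH^\infty$ with $\|u_0-f\|_{\cH^r}<\eta$ and $t_0\ge1$ such that the solution of \eqref{nls} satisfies
\[
\|u(t)\|_{H^s(\R^{1+d})}\ge c\,5^{-s}\,t^{\frac{s-28}{178}}\qquad\text{for all } s\ge0\text{ and all } t\ge t_0.
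\]
\end{theorem}

Thus the analogue of Bourgain's subpolynomial bound fails for \eqref{nls}, already in two space dimensions and for small smooth data. Moreover, the exponent in any polynomial upper bound must grow at least linearly in $s$. Polynomial growth along a sequence of times is typical:

\begin{corollary}[Generic growth]\label{generic}
Let $s>28$ and $0<\gamma<\frac{s-28}{178}$. The set of $u_0\in\cH^s$ for which $\limsup_{t\to\infty}t^{-\gamma}\|u(t)\|_{H^s}=\infty$ contains a dense $G_\delta$ subset of $\cH^s$.
\end{corollary}

The proof starts from the method by which X. Cheng, Z. Guo, K. Yang and L. Zhao \cite{CGYZ}, following Z. Hani and B. Pausader \cite{HP}, proved scattering on $\R^2\times\T$. A profile that is very wide in $x$ is approximated by a solution of a resonant system, the non-resonant terms are removed by integration by parts in time, and profiles with orthogonal frames evolve independently. In \cite{CGYZ} this carries a scattering bound from the resonant system to the equation. Here we use it to carry growth.

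With one free direction the cubic power is mass-subcritical. Dispersion in $x$ then disappears in the large-scale limit, while transport survives. Two overlapping profiles, whose relative velocity is comparable to the mass per unit of rescaled length, lead to
\begin{equation}\label{limit}
\begin{cases}
i\partial_\tau A=R(A,A,A)+2R(B,B,A),\\
i(\partial_\tau+\partial_X)B=R(B,B,B)+2R(A,A,B),
\end{cases}
\end{equation}
where $R$ is the resonant nonlinearity \eqref{R}. At each point $X$, we take $A$ to be a ground state of $H$ displaced in phase space. This is a stable solution, and the displacement is a free function of $X$. A weak wave $B$ that travels through $A$ experiences this function as a control. We choose it so that $B$ climbs the spectrum of $H$ one level at a time. The result is the following finite-time statement, in which $\Phi_t$ is the flow of \eqref{nls} and $P^y_{\ge\kappa}$ is the sharp Fourier projection to $y$-frequencies of size at least $\kappa$.

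\begin{theorem}[Transfer to level $K$]\label{finite}
For every sufficiently large integer $K$ there is a Schwartz function $\varphi_K$ such that $\|\varphi_K\|_{\cH^r}\lesssim_rK^{-1}$ for every $r\ge0$, and
\[
\big\|P^y_{\ge\sqrt K/3}\Phi_t\varphi_K\big\|_{L^2}\gtrsim K^{-14}\qquad\text{for } 2K^{89}\le t\le2(2K)^{89}.
\]
\end{theorem}

The climb lasts about $K^5$ nonlinear times, so the usual stability theory loses a factor $e^{CK^5}$. We overcome this loss by constructing, in a space of functions analytic in $X$, an approximate solution whose error is about $e^{-K^6}$. This construction needs only a polynomial bound for the linearization of \eqref{limit}.

Several other ingredients have known sources. The displacement symmetry is Kohn's theorem \cite{Ko}, and population transfer by weak resonant pulses is standard in quantum control \cite{Cham}. Resonant transport systems appear in multiphase geometric optics \cite{CDS}. Exponentially accurate analytic approximations were used against Gronwall losses by P. G\'erard \cite{Ge} and L. Thomann \cite{Th}. Low modes serve as a time-periodic potential for high modes in the work of A. Maspero and F. Murgante \cite{MM}, and Baire's theorem was applied to norm growth by Z. Hani \cite{Ha}.

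\begin{remark}
The numbers $28$ and $178$ have not been optimized, and we prove no growth for $1<s\le28$. The function $u_0-f$ is a sum of widely separated profiles. It is not localized in $x$, so the theory of \cite{HT} does not apply to it.
\end{remark}

Section \ref{s2} recalls the Cauchy theory and proves the decoupling of distant profiles. Section \ref{s3} studies the resonant system and constructs the control. Section \ref{s4} contains the large-scale approximation and the proof of Theorem \ref{finite}. Theorem \ref{main} and Corollary \ref{generic} are deduced in Section \ref{s5}.

\subsection{Notation and Preliminaries}
Implicit constants and constants $C,c$ are absolute unless a dependence is indicated. In particular they do not depend on $K$, which is always large. For $z,w\in\C^d$ we write $z\cdot w=\sum z_jw_j$, with no conjugation. Inner products are linear in the first argument.

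Let $a_j=(y_j+\partial_{y_j})/\sqrt2$ and $N=\sum a_j^*a_j$, so that $H=2N+d$. The ground state is $g=\pi^{-d/4}e^{-|y|^2/2}$. We let $Y$ be the domain of $N$, with
\[
\|f\|_Y=\|(N+1)f\|_{L^2}\sim\|f\|_{H^2}+\||y|^2f\|_{L^2}.
\]
Since $d\le2$, $Y$ is an algebra and embeds in $L^\infty$.

For $d=1$ we use the Hermite basis $g_k=(k!)^{-1/2}(a^*)^kg$. For $d=2$ we use
\[
a_\pm^*=\frac{a_1^*\pm ia_2^*}{\sqrt2},\qquad g_{j,l}=\frac{(a_+^*)^j(a_-^*)^lg}{\sqrt{j!\,l!}},
\]
and we define coordinates $z_\pm$ on $\C^2$ by $z\cdot a^*=z_+a_+^*+z_-a_-^*$. We single out unit vectors $e_k$ with $Ne_k=ke_k$:
\[
e_k=g_k\quad(d=1),\qquad\qquad e_{2l}=g_{l,l},\quad e_{2l+1}=g_{l+1,l}\quad(d=2).
\]

For $z\in\C^d$, let $D(z)=\exp(z\cdot a^*-\bar z\cdot a)$. Up to a constant phase, this unitary operator is translation by $\sqrt2\re z$ followed by multiplication by $e^{i\sqrt2\im z\cdot y}$. We recall the identities
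\begin{equation}\label{weyl}
\begin{gathered}
e^{-i\vartheta N}D(z)=D(e^{-i\vartheta}z)e^{-i\vartheta N},\qquad D(z)^*D(z+w)=e^{-i\im(z\cdot\bar w)}D(w),\\
D(z)g=e^{-z\cdot\bar z/2}E_z,\qquad E_z:=e^{z\cdot a^*}g=e^{\sqrt2z\cdot y-z\cdot z/2}\,g .
\end{gathered}
\end{equation}
The operators $D(z)$ with $|z|\le5$ are uniformly bounded on the domain of each power of $N$.

\section{Wellposedness and decoupling of profiles}\label{s2}

This section contains the two facts about the flow $\Phi_t$ that we need. The first is standard.

\begin{proposition}[Global wellposedness]\label{gwp}
For $s\ge2$ and $u_0\in\cH^s$, equation \eqref{nls} has a unique solution $u\in C(\R;\cH^s)$. The map $u_0\mapsto u$ is continuous from $\cH^2$ to $C([-T,T];\cH^2)$ for every $T$.
\end{proposition}

\begin{proof}
By Mehler's formula, the linear flow obeys the Euclidean Strichartz estimates on bounded time intervals. The span of $\nabla_{x,y}$ and $y$ is closed under commutation with $-\partial_x^2+H$, and the equation is energy-subcritical. The usual contraction argument and the conservation laws (see \cite{Ca,ACS}) therefore give a global solution in $\cH^1$, with
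\[
u\in L^{8/(d+1)}_{\rm loc}W^{1,4}\subset L^2_{\rm loc}L^\infty .
\]
Higher regularity persists because $\||u|^2u\|_{\cH^s}\lesssim_s\|u\|_{L^\infty}^2\|u\|_{\cH^s}$. Uniqueness and continuity follow from Gronwall's inequality in the algebra $\cH^2$.
\end{proof}

The second fact is the decoupling of nonlinear profiles, for frames that differ by a translation. Write $f^{x_0}(x,y)=f(x-x_0,y)$.

\begin{lemma}[Decoupling of nonlinear profiles]\label{decouple}
Let $f,\varphi\in\cH^2$ and $T,\kappa>0$. As $x_0\to\infty$, uniformly for $0\le t\le T$,
\[
\|P^y_{\ge\kappa}\Phi_t(f+\varphi^{x_0})\|_{L^2}^2=\|P^y_{\ge\kappa}\Phi_tf\|_{L^2}^2+\|P^y_{\ge\kappa}\Phi_t\varphi\|_{L^2}^2+o(1).
\]
\end{lemma}

\begin{proof}
Let $u=\Phi_tf$ and $v=\Phi_t\varphi$. The sum $u+v^{x_0}$ solves \eqref{nls} up to cubic terms, each containing both $u$ and $v^{x_0}$ or their conjugates. The orbits of $u$ and $v$ over $[0,T]$ are compact in the algebra $\cH^2$, in which $C_c^\infty$ is dense. Hence these terms tend to zero in $\cH^2$, uniformly in $t$. Gronwall's inequality gives
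\[
\Phi_t(f+\varphi^{x_0})=u+v^{x_0}+o(1)\quad\text{in }C([0,T];\cH^2).
\]
By compactness again, $\langle P^y_{\ge\kappa}u,(P^y_{\ge\kappa}v)^{x_0}\rangle\to0$ uniformly in $t$.
\end{proof}

\section{The resonant system}\label{s3}

In this section all functions depend on $y$ and on at most one real parameter. Subsection \ref{ss31} computes the linearization of the resonant system at a displaced ground state. Subsection \ref{ss32} uses the displacement as a control.

\subsection{Linearization at the ground state}\label{ss31}
Define
\begin{equation}\label{R}
\begin{gathered}
Q_\vartheta(f_1,f_2,f_3)=e^{i\vartheta N}\Big(e^{-i\vartheta N}f_1\;\overline{e^{-i\vartheta N}f_2}\;e^{-i\vartheta N}f_3\Big),\\
R=\frac1{2\pi}\int_0^{2\pi}Q_\vartheta\,\mathrm d\vartheta .
\end{gathered}
\end{equation}
These maps are symmetric in $f_1,f_3$. They are uniformly bounded from $Y\times Y\times Y$ to $Y$ and from $Y\times Y\times L^2$ to $L^2$. Translations and modulations commute with the product $f_1\bar f_2f_3$, so \eqref{weyl} gives
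\begin{equation}\label{cov}
R(D(z)f_1,D(z)f_2,D(z)f_3)=D(z)R(f_1,f_2,f_3).
\end{equation}
We set
\[
\sC=R(g,g,\cdot),\qquad \sC_z=R(D(z)g,D(z)g,\cdot)=D(z)\sC D(z)^* .
\]
The operator $\sC$ is the average of $e^{i\vartheta N}g^2e^{-i\vartheta N}$. It is bounded and self-adjoint, and it commutes with $N$. Since $z\mapsto D(z)g\in Y$ is smooth,
\begin{equation}\label{lip}
\|\sC_z-\sC_w\|_{L^2\to L^2}\lesssim|z-w|\qquad\text{for }|z|,|w|\le5.
\end{equation}

\begin{lemma}[Spectrum of the linearization]\label{spec}
Let $c_0=(2\pi)^{-d/2}$. Then $R(g,f,g)=c_0\overline{\langle f,g\rangle}\,g$, and
\[
\sC g_k=c_0\binom{2k}{k}4^{-k}g_k\quad(d=1),\qquad \sC g_{j,l}=c_0\binom{j+l}{j}2^{-j-l}g_{j,l}\quad(d=2).
\]
\end{lemma}

\begin{proof}
We have $Q_\vartheta(g,f,g)=e^{i\vartheta N}(g^2e^{i\vartheta N}\bar f)$. As $N\ge0$, only the kernel of $N$ contributes to the average, in both exponentials. Since $\int g^4=c_0$, this proves the first formula.

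A Gaussian integration gives
\[
\langle g^2E_z,E_w\rangle=c_0\exp\big(-\tfrac14(z-\bar w)\cdot(z-\bar w)\big).
\]
The function $\langle\sC E_z,E_w\rangle$ consists of the terms of this power series that have equal degrees in $z$ and $\bar w$.

For $d=1$ we have $E_z=\sum z^kg_k/\sqrt{k!}$. The coefficient of $z^k\bar w^k$ in the exponential is $4^{-k}\binom{2k}{k}/k!$.

For $d=2$ we have $E_z=\sum z_+^jz_-^lg_{j,l}/\sqrt{j!\,l!}$, and the exponent equals $\frac12(z_+-\bar w_-)(\bar w_+-z_-)$. The terms of equal degree are the monomials $z_+^jz_-^l\bar w_+^j\bar w_-^l$. Their coefficients are
\[
\frac{2^{-j-l}}{(j+l)!}\binom{j+l}{j}^2=\frac{2^{-j-l}}{j!\,l!}\binom{j+l}{j}.
\]
Comparing coefficients finishes the proof.
\end{proof}

The consecutive gaps of $\sC$ are unequal, and this allows us to drive one transition at a time. Fix $k\ge4$. Let $\sa^*$ be the operator among $a^*$, $a_+^*$, $a_-^*$ that takes $e_k$ to a multiple of $e_{k+1}$. Let $f_0,f_1,\dots$ be the chain of basis vectors through $e_k$ along which $\sa^*$ acts, so that
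\[
\sa^*f_n=\sqrt{n+1}\,f_{n+1},\qquad \sa f_n=\sqrt n\,f_{n-1},\qquad 2\sC f_n=\gamma_nf_n .
\]
Then $e_k=f_j$ and $e_{k+1}=f_{j+1}$ for an index $j$ with $k/3\le j\le k$. We claim that
\begin{equation}\label{anh}
|\gamma_{n-1}-2\gamma_n+\gamma_{n+1}|\gtrsim k^{-5/2}\qquad\text{for }n=j,\ j+1.
\end{equation}
For $d=1$ the second difference equals $3\gamma_{n-1}/(4n(n+1))$, and $\gamma_{n-1}\sim k^{-1/2}$. For $d=2$, let $l$ be the index that stays fixed along the chain. The second difference equals
\[
\gamma_n\,\frac{(n-l)^2+2(n-l)-(n+l)}{2(n+1)(n+l)}.
\]
Here $|n-l|\le1$ and $n+l\ge4$. The numerator is therefore at most $-(n+l)/4$, while $\gamma_n\sim k^{-1/2}$. This proves \eqref{anh}.

\subsection{Transfer to high levels}\label{ss32}
We first record how a moving displacement acts.

\begin{lemma}[Moving frame]\label{frame}
Let $z$ be a Lipschitz function from an interval to $\C^d$ with $|z|\le5$, and let $p$ be a bounded real function. The flow of $i\psi'=2p\,\sC_z\psi$ is unitary on $L^2$. Its norm on $Y$, between any two times, is $O\big((1+\int|z'|)^2\big)$. Up to a scalar phase, $v=D(z)^*\psi$ solves
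\begin{equation}\label{moving}
iv'=2p\,\sC v-i\big(z'\cdot a^*-\bar z'\cdot a\big)v .
\end{equation}
\end{lemma}

\begin{proof}
The generator is self-adjoint and is bounded on the domain of each power of $N$. We may thus take $\psi$ to be a Schwartz function of $y$. Equation \eqref{moving} follows from the second identity in \eqref{weyl}.

Since $[N,\sC]=0$, $[N,a^*]=a^*$ and $[N,a]=-a$, we have
\[
\big|(\|v\|_Y)'\big|\lesssim|z'|\,\|(N+1)^{1/2}v\|_{L^2}\le|z'|\,\|v\|_Y^{1/2}\|v\|_{L^2}^{1/2}.
\]
The $L^2$ norm is constant. Hence $\|v\|_Y^{1/2}$ changes by at most $C\|v\|_{L^2}^{1/2}\int|z'|$.
\end{proof}

\begin{proposition}[Climbing the spectrum]\label{climb}
Let $\Lambda=K^5$. There is a Lipschitz function $z:\R\to\C^d$, equal to $0$ on $(-\infty,0]$ and to a constant $z_\infty$ on $[\Lambda,\infty)$, with
\[
|z|\le5,\qquad |z'|\le1,\qquad \int|z'|\lesssim\sqrt K,
\]
and with the following property. The solution of $i\psi'=2\sC_{z(X)}\psi$, $\psi(0)=e_4$, satisfies
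\[
\|\psi(\Lambda)-e^{i\alpha}D(z_\infty)e_K\|_{L^2}\lesssim K^{-1/2}\qquad\text{for some }\alpha\in\R.
\]
\end{proposition}

\begin{proof}
We use $K-4$ consecutive intervals of length $L=K^4$, one for each transition $k\to k+1$ with $4\le k<K$. Afterwards we keep $z$ constant, and $D(z)e_K$ is then an eigenvector of the generator. By unitarity, it suffices to arrange that on the interval of index $k$ the flow of \eqref{moving}, with $p=1$, takes $e_k$ to a unimodular multiple of $e_{k+1}$, up to an error $O(K^{-3/2})$.

We use the notation of \eqref{anh} and measure $X$ from the start of the interval. Set
\[
\nu=\gamma_{j+1}-\gamma_j,\qquad \Omega=\frac\pi{2L},\qquad \varepsilon=\frac\Omega{\sqrt{j+1}}.
\]
We move only the coordinate of $z$ that multiplies $\sa^*$, with velocity $i\varepsilon e^{i(\beta-\nu X)}$. The phase $\beta$ is chosen below. Put $\mathsf n=\sa^*\sa$ and $v=e^{-i\gamma_jX}e^{i(\beta-\nu X)(\mathsf n-j)}\tilde v$. Then \eqref{moving} becomes the autonomous equation
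\[
i\tilde v'=\Gamma\tilde v,\qquad \Gamma=\Gamma_0+\varepsilon(\sa+\sa^*),\qquad \Gamma_0=2\sC-\gamma_j-\nu(\mathsf n-j).
\]
The operator $\Gamma_0$ annihilates $f_j$ and $f_{j+1}$. Its eigenvalues on $f_{j-1}$ and $f_{j+2}$ are the two second differences in \eqref{anh}.

For $F_\pm=f_j\pm f_{j+1}$ we find
\[
\Gamma F_\pm=\pm\Omega F_\pm+r_\pm,\qquad r_\pm=\varepsilon\sqrt j\,f_{j-1}\pm\varepsilon\sqrt{j+2}\,f_{j+2}.
\]
Let $q_\pm\in\operatorname{span}\{f_{j-1},f_{j+2}\}$ solve $\Gamma_0q_\pm=r_\pm$. By \eqref{anh}, $\|q_\pm\|_{L^2}\lesssim\Omega K^{5/2}$. Furthermore,
\[
(\Gamma\mp\Omega)(F_\pm-q_\pm)=-\big(\varepsilon(\sa+\sa^*)\mp\Omega\big)q_\pm=O_{L^2}(\Omega^2K^{5/2}).
\]
Since $L\Omega=\pi/2$, Duhamel's formula gives
\[
e^{-iL\Gamma}F_\pm=\mp iF_\pm+O_{L^2}(\Omega K^{5/2}).
\]
Adding the two identities, we obtain $e^{-iL\Gamma}f_j=-if_{j+1}+O_{L^2}(K^{-3/2})$. This holds for every $\beta$.

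It remains to bound $z$. During this step the moving coordinate travels a distance $\varepsilon L=\pi/(2\sqrt{j+1})$. Summing over $k$ gives $\int|z'|\lesssim\sqrt K$. The net increment has modulus at most $\pi/2$, and $\beta$ rotates it freely. We choose $\beta$ so that the increment points opposite to the current value of the coordinate. Each coordinate then has modulus at most $\pi/2$ at the end of every step, and at most $\pi$ at all times. Hence $|z|\le\sqrt2\,\pi<5$.
\end{proof}

\section{Approximation of large-scale profiles}\label{s4}

We now realize the motion of Proposition \ref{climb} inside a solution of \eqref{nls}. The parameters are fixed as follows:
\begin{equation}\label{par}
\begin{gathered}
\Lambda=K^5,\qquad \cT=2^{90}\Lambda,\qquad b=K^{-13},\\
\rho=K^{-16},\qquad M=K^6,\qquad \Xi=K^{23},\\
\mu=K^{-7},\qquad h=K^{-70},\qquad \epsilon=K^{-42},\qquad \lambda=K^{77}.
\end{gathered}
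\end{equation}
Note that $\epsilon^2=h\mu^2=\mu/\lambda$ and $\lambda^{-2}=h\epsilon^2$. The slow variables are $\tau=\epsilon^2t\in[0,\cT]$ and $X=x/\lambda$.

\subsection{The rescaled equation}
To a finite family $V=(V_m(\tau,X))_{m\in\mathbb Z}$ of $Y$-valued functions we associate
\[
\cS[V](t,x)=\epsilon\,e^{-itH}\sum_me^{i(m\mu x/2-m^2\mu^2t/4)}\,V_m(\epsilon^2t,x/\lambda).
\]
A direct computation gives, for $\tilde u=\cS[V]$,
\begin{equation}\label{resc}
(i\partial_t+\partial_x^2-H)\tilde u-|\tilde u|^2\tilde u=\epsilon^2\,\cS\Big[i(\partial_\tau+m\partial_X)V+h\partial_X^2V-\cN_{\tau/2h}(V)\Big].
\end{equation}
Here $m$ acts as multiplication by the index. With $J=4/\mu^2=4K^{14}$, the nonlinearity is
\[
\cN_\vartheta(V)_m=\sum_{m_1-m_2+m_3=m}e^{i\omega\vartheta}\,Q_{J\vartheta}(V_{m_1},V_{m_2},V_{m_3}),
\]
where $\omega=(m_1-m_2)(m_3-m_2)$. It is $2\pi$-periodic in $\vartheta$.

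The function $Q_{J\vartheta}$ has period $2\pi/J$, so a term has mean zero unless $J$ divides $\omega$. If $V$ is supported in $|m|\le M$, then $|\omega|\le4M^2<J$. The mean of $\cN_\vartheta(V)$ is therefore
\[
\cR(V)_m=\sum_{m_1-m_2+m_3=m,\ \omega=0}R(V_{m_1},V_{m_2},V_{m_3}),
\]
which is again supported in $|m|\le M$. For families supported in $\{0,1\}$, the equation $i(\partial_\tau+m\partial_X)V=\cR(V)$ is the system \eqref{limit}. We write $\cN'_\vartheta=\cN_\vartheta-\cR$.

We work with functions that are analytic in $X$. Consider the maps $f$ from the strip $\{|\im X|\le\rho\}$ to $Y$ that are holomorphic in the interior, and for which $\sigma\mapsto f(\cdot+i\sigma)$ is continuous from $[-\rho,\rho]$ to $C_0(\R;Y)\cap L^2(\R;Y)$. They form a Banach space with norm
\[
|f|_\rho=\sup_{|\sigma|\le\rho}\Big(\|f(\cdot+i\sigma)\|_{L^\infty Y}+\Lambda^{-1/2}\|f(\cdot+i\sigma)\|_{L^2Y}\Big).
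\]
Real translations and $e^{i\vartheta N}$ act on this space as strongly continuous groups of isometries. For families we set
\[
\|V\|=\sum_me^{|m|}\,|V_m|_\rho .
\]
For complex $X$, the middle argument of $Q_\vartheta$ and $R$ is evaluated at $\bar X$. This preserves holomorphy. The trilinear forms that define $\cN_\vartheta$ and $\cR$ are then bounded in $\|\cdot\|$ by an absolute constant.

Fix a real even function $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. Let $\Pi$ be the Fourier multiplier $\chi(\xi/\Xi)$ in $X$, acting by convolution along horizontal lines. Then
\begin{equation}\label{bern}
\|\partial_X^n\Pi V\|\lesssim\Xi^n\|V\|,\qquad n=0,1,2.
\end{equation}

\subsection{The two profiles and their stability}
Let $G_\delta(X)=\pi^{-1/2}\delta^{-1}e^{-X^2/\delta^2}$. With $z$ as in Proposition \ref{climb}, define the entire functions
\[
\zeta=z*G_{1/K},\qquad \phi=\mathbf 1_{[-\Lambda,2\Lambda]}*G_1 .
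\]
On the real line we have $0\le\phi\le1$, $|\zeta|\le5$, $|\zeta^{(n)}|\lesssim_nK^n$, and
\begin{equation}\label{moll}
\int|\zeta'|\lesssim\sqrt K,\qquad \int|\zeta-z|\lesssim K^{-1/2},\qquad \int_0^\Lambda|1-\phi^2|\lesssim K^{-1/2}.
\end{equation}
On the strip, $|\zeta|+|\zeta'|\lesssim1$ and $|\phi^{(n)}(X)|\lesssim_n\exp(-\operatorname{dist}(\re X,[-\Lambda,2\Lambda]))$.

The first profile is placed in the component $m=0$. For real $X$ it is
\[
A(\tau,X)=\phi(X)\,e^{-ic_0\tau\phi(X)^2}\,D(\zeta(X))g .
\]
By \eqref{weyl}, it extends holomorphically when $\bar\zeta(X)$ is replaced by $\overline{\zeta(\bar X)}$. By \eqref{cov} and Lemma \ref{spec}, it solves $i\partial_\tau A=\cR(A)$ exactly. On the strip we have $\tau|\im\phi^2|\lesssim\cT\rho\lesssim1$. Consequently $\|A(\tau)\|\lesssim1$ and $\|\partial_XA\|_Y\lesssim K^5$, and so
\begin{equation}\label{near}
\|A(\tau,X)-A(\tau,\re X)\|_Y\lesssim\rho K^5=K^{-11}.
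\end{equation}
The linearization of $\cR$ at $A$ is
\[
(\cL W)_m=2R(A,A,W_m)+\mathbf 1_{m=0}\,R(A,W_0,A).
\]
The term $R(A,W_{-m},A)$ is absent for $m\ne0$ because it has $\omega=m^2$.

\begin{lemma}[Stability theory]\label{stab}
Let $W$ solve $i(\partial_\tau+m\partial_X)W=\cL W$, and let $0\le\tau'\le\tau\le\cT$. Then
\[
|W_0(\tau)|_\rho\lesssim K^5\,|W_0(\tau')|_\rho,\qquad |W_m(\tau)|_\rho\lesssim K\,|W_m(\tau')|_\rho\quad\text{for }m\ne0 .
\]
\end{lemma}

\begin{proof}
The components decouple. For $m\ne0$, the equation is an ordinary differential equation in $Y$ along each line $X=X_0+m\tau$. For $m=0$, it is an ordinary differential equation for the pair $(W_0(X),W_0(\bar X))$. It suffices to bound the propagators of these equations uniformly.

We may replace the coefficients $A(\tau,X)$ and $A(\tau,\bar X)$ by $A(\tau,\re X)$. Indeed, by \eqref{near} this changes the generator by $O(K^{-11})$. If the new propagator is bounded by $S\lesssim K^5$, then Gronwall's inequality bounds the old one by $S\exp(CSK^{-11}\cT)\lesssim S$.

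For $m\ne0$ the new equation is $i\partial_\tau w=2\phi^2\sC_\zeta w$, with $\phi$ and $\zeta$ evaluated at $\re X_0+m\tau$. This point moves monotonically, so the variation of $\zeta$ along it is $O(\sqrt K)$ by \eqref{moll}. Lemma \ref{frame} gives $S\lesssim K$.

For $m=0$, both $W_0(X)+W_0(\bar X)$ and $i(W_0(X)-W_0(\bar X))$ solve
\[
i\partial_\tau w=2R(A,A,w)+R(A,w,A)
\]
at the fixed real point $\re X$. Write $w=e^{-ic_0\tau\phi^2}D(\zeta)v$. By \eqref{cov} and Lemma \ref{spec},
\[
i\partial_\tau v=\phi^2\big((2\sC-c_0)v+c_0\overline{\langle v,g\rangle}\,g\big).
\]
On the orthogonal complement of $g$, this flow is an isometry of $Y$. The coefficient $v_0=\langle v,g\rangle$ obeys $i\partial_\tau v_0=2c_0\phi^2\re v_0$. Thus $\re v_0$ is constant and $\im v_0$ grows at most linearly. Hence $S\lesssim\cT\lesssim K^5$.
\end{proof}

The second profile is placed in the component $m=1$. It is the solution of
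\[
i(\partial_\tau+\partial_X)B=2R(A,A,B),\qquad B(0,X)=b\,e^{-X^2/\Lambda^2}e_4 .
\]

\begin{lemma}[The travelling profile]\label{signal}
We have $\|B(\tau)\|\lesssim K^{-12}$ on $[0,\cT]$. If $-\Lambda\le X_0\le0$ and $2\Lambda\le\tau\le\cT$, then for some $\alpha=\alpha(\tau,X_0)\in\R$,
\[
B(\tau,X_0+\tau)=b\,e^{-X_0^2/\Lambda^2}\Big(e^{i\alpha}D(z_\infty)e_K+O_{L^2}(K^{-1/2})\Big).
\]
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{stab}. Along the real characteristic, parametrized by $X=X_0+\tau$, the equation reads $i\psi'=2\phi^2\sC_\zeta\psi$. We compare it with $i\psi'=2p\,\sC_z\psi$, where $p=1$ on $[0,\Lambda]$ and $p=\phi^2$ elsewhere. Both flows are unitary. By \eqref{lip} and \eqref{moll}, they differ by $O(K^{-1/2})$ as operators on $L^2$.

For the second flow, $e_4$ is an eigenvector of the generator when $X\le0$, and $D(z_\infty)e_K$ is one when $X\ge\Lambda$. On $[0,\Lambda]$ we apply Proposition \ref{climb}. Since $X_0\le0$ and $X_0+\tau\ge\Lambda$, the claim follows.
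\end{proof}

\subsection{Approximation of the solution}
Let $\mathbf 1_M$ denote restriction to $|m|\le M$. For families supported in $|m|\le M$, consider the auxiliary problem
\begin{equation}\label{aux}
\begin{cases}
i(\partial_\tau+m\partial_X)V=\cR(V)+\mathbf 1_M\cN'_{\tau/2h}(\Pi V)-h\partial_X^2\Pi V,\\
V(0)=A(0)+B(0).
\end{cases}
\end{equation}
The dispersion and the non-resonant terms are truncated in $X$-frequency, while the resonant term and the transport are not. The right side is locally Lipschitz in $\|\cdot\|$. So \eqref{aux} has a unique mild solution, which continues as long as its norm stays bounded.

\begin{proposition}[Large-scale profiles]\label{large}
The solution of \eqref{aux} exists on $[0,\cT]$ and satisfies $\|V-A-B\|\lesssim K^{-14}$ there.
\end{proposition}

\begin{proof}
We argue by continuity, on an interval $[0,\tau_*]\subset[0,\cT]$ where $\|V-A-B\|\le K^{-13}$. On this interval $\|V\|\lesssim1$ and $\|V-A\|\lesssim K^{-12}$. Since $h\Xi^2=K^{-24}$, the right side of \eqref{aux} is $O(1)$. Applying $\Pi$ to the equation and using \eqref{bern}, we see that $\Pi V$ is continuously differentiable in $\tau$, with
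\begin{equation}\label{dt}
\|\partial_\tau\Pi V\|\lesssim M\Xi .
\end{equation}

We remove the non-resonant terms by integration by parts in time. The trilinear form $\mathcal B_\vartheta=\int_0^\vartheta\cN'_{\vartheta'}\,\mathrm d\vartheta'$ is periodic in $\vartheta$, because $\cN'_\vartheta$ has mean zero. It is therefore uniformly bounded. Set
\[
Z(\tau)=-2ih\,\mathbf 1_M\mathcal B_{\tau/2h}(\Pi V(\tau)).
\]
Then $Z(0)=0$ and $\|Z\|\lesssim h$. By \eqref{bern} and \eqref{dt},
\[
i(\partial_\tau+m\partial_X)Z=\mathbf 1_M\cN'_{\tau/2h}(\Pi V)+O(hM\Xi).
\]
Hence $W=V-A-B-Z$ vanishes at $\tau=0$ and satisfies
\begin{align*}
i(\partial_\tau+m\partial_X)W-\cL W={}&\big[\cR(V)-\cR(A)-\cL(V-A)\big]\\
&+\cL Z-h\partial_X^2\Pi V+O(hM\Xi).
\end{align*}
The bracket is $O(\|V-A\|^2)=O(K^{-24})$. The remaining terms are $O(h\Xi^2)=O(K^{-24})$. Duhamel's formula and Lemma \ref{stab} give
\[
\|W\|\lesssim K^5\,\cT\,K^{-24}\lesssim K^{-14}.
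\]
Thus $\|V-A-B\|\lesssim K^{-14}$, which improves the hypothesis for large $K$.
\end{proof}

We define $\varphi_K=\cS[V](0)$. Explicitly,
\begin{equation}\label{data}
\varphi_K(x,\cdot)=\epsilon\,\phi(x/\lambda)\,D(\zeta(x/\lambda))g+\epsilon\,b\,e^{i\mu x/2}\,e^{-x^2/(\lambda\Lambda)^2}e_4 .
\end{equation}
This is a Schwartz function. Each $x$-derivative costs a factor at most $K/\lambda+\mu\le1$, up to a constant, and the $y$-profiles lie in a bounded set of Schwartz functions. Therefore
\begin{equation}\label{small}
\|\varphi_K\|_{\cH^r}\lesssim_r\epsilon(\lambda\Lambda)^{1/2}=K^{-1}.
\end{equation}

\begin{proposition}[Exponential accuracy]\label{exact}
Let $u=\Phi_t\varphi_K$ and $\tilde u=\cS[V]$. Then
\[
\|u(t)-\tilde u(t)\|_{H^1_xY}\le e^{-M/2}\qquad\text{for }0\le t\le\cT/\epsilon^2 .
\]
\end{proposition}

\begin{proof}
By \eqref{resc} and \eqref{aux}, $\tilde u$ solves \eqref{nls} with error $\epsilon^2\cS[E]$, where
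\[
E=h\partial_X^2(1-\Pi)V-(1-\mathbf 1_M)\cN'_{\tau/2h}(\Pi V)+\big[\cN'_{\tau/2h}(\Pi V)-\cN'_{\tau/2h}(V)\big].
\]
We estimate $E$ on the real line, in the norm $\|F\|_*=\sum_m\|F_m\|_{H^1(\R;Y)}$. The trilinear forms are bounded in this norm too. Shifting the contour and using Plancherel's theorem gives
\[
\|e^{\rho|\xi|}\widehat F_m(\xi)\|_{L^2_\xi Y}\lesssim\Lambda^{1/2}|F_m|_\rho .
\]
It follows that
\begin{gather*}
\|F\|_*\le K^C\|F\|,\qquad \|(1-\mathbf 1_M)F\|_*\le K^Ce^{-M}\|F\|,\\
\|\partial_X^n(1-\Pi)F\|_*\le K^Ce^{-\rho\Xi/2}\|F\|\quad\text{for }n=0,1,2.
\end{gather*}
Since $\|V\|\lesssim1$ and $\rho\Xi=K^7$, we obtain $\|E\|_*\le K^Ce^{-M}$.

The family $E$ is supported in $|m|\le3M$. We have $3M\mu\le1$, $\lambda\ge1$ and $\epsilon\lambda^{1/2}\le1$, so
\[
\|\cS[E]\|_{H^1_xY}\lesssim\|E\|_*\le K^Ce^{-M}.
\]
Cauchy's estimate and $\lambda\rho\ge1$ give in the same way $\|\tilde u\|_{W^{1,\infty}_xY}\lesssim\epsilon$.

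By Proposition \ref{gwp}, $w=u-\tilde u$ is continuous with values in $H^1_xY$, and $w(0)=0$. The linear flow is unitary on this space. As long as $\|w\|_{H^1_xY}\le\epsilon$, we also have $\|w\|_{L^\infty_xY}\lesssim\epsilon$, and the product rule yields
\[
\big\||u|^2u-|\tilde u|^2\tilde u\big\|_{H^1_xY}\lesssim\epsilon^2\|w\|_{H^1_xY}.
\]
Duhamel's formula and Gronwall's inequality then give
\[
\|w(t)\|_{H^1_xY}\le\cT K^Ce^{C\cT-M}\le e^{-M/2},
\]
because $\cT\lesssim K^5$ and $M=K^6$. The right side is less than $\epsilon/2$, so the bound extends by continuity to the whole interval.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
The bound on the data is \eqref{small}. Write $P=P^y_{\ge\sqrt K/3}$.

We first show that $e_K$ has a fixed amount of mass at high frequency. The operator $-\Delta_y-|y|^2=-\sum(a_j^2+a_j^{*2})$ has expectation zero in $e_K$. Hence $\|\nabla e_K\|_{L^2}^2=K+d/2$. Also $\|\Delta e_K\|_{L^2}\lesssim K$. Splitting the frequencies at $\sqrt K/2$ and using the Cauchy--Schwarz inequality, we get
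\[
K\le\frac K4+CK\,\|P^y_{\ge\sqrt K/2}e_K\|_{L^2},\qquad\text{so}\qquad \|P^y_{\ge\sqrt K/2}e_K\|_{L^2}\ge c_1>0 .
\]
The operator $D(z)$ shifts frequencies by at most $\sqrt2|z|$. By \eqref{weyl}, for all $t$ and all $|z|\le5$,
\begin{equation}\label{tails}
\|Pe^{-itH}D(z)e_K\|_{L^2}\ge c_1,\qquad \|Pe^{-itH}D(z)g\|_{L^2}\lesssim e^{-cK}.
\end{equation}

The range of $t$ in the theorem is exactly $2\Lambda\le\tau\le\cT$. For such $t$, let $x$ satisfy $-\Lambda\le x/\lambda-\tau\le0$. Lemma \ref{signal}, Proposition \ref{large} and \eqref{tails} give
\[
\|P\tilde u(t,x,\cdot)\|_{L^2_y}\ge\epsilon\Big(e^{-1}b\,(c_1-CK^{-1/2})-Ce^{-cK}-CK^{-14}\Big)\gtrsim\epsilon b .
\]
These $x$ fill an interval of length $\lambda\Lambda$. Therefore
\[
\|P\tilde u(t)\|_{L^2}\gtrsim\epsilon b(\lambda\Lambda)^{1/2}=K^{-14}.
\]
By Proposition \ref{exact}, the same bound holds for $u$.
\end{proof}

\section{Existence of growing solutions}\label{s5}

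In this last section we place the profiles $\varphi_K$ far from one another and add them. Their time windows cover a half-line, and this gives the lower bound at all large times.

\begin{proof}[Proof of Theorem \ref{main}]
Let $K_0$ be a large integer. For $j\ge1$ put
\[
K_j=2^jK_0,\qquad T_j=2K_j^{89},\qquad P_j=P^y_{\ge\sqrt{K_j}/3}.
\]
By Theorem \ref{finite}, there is an absolute constant $c>0$ such that
\begin{equation}\label{each}
\|P_j\Phi_t\varphi_{K_j}\|_{L^2}\ge2cK_j^{-14}\qquad\text{for }T_j\le t\le T_{j+1}.
\end{equation}
Set $f_0=f$ and $f_n=f_{n-1}+\varphi_{K_n}^{x_n}$. Using Lemma \ref{decouple}, we choose $x_n$ so large that
\begin{equation}\label{glue}
\|P_j\Phi_tf_n\|_{L^2}^2\ge\|P_j\Phi_tf_{n-1}\|_{L^2}^2+\|P_j\Phi_t\varphi_{K_n}\|_{L^2}^2-K_n^{-30}
\end{equation}
for all $1\le j\le n$ and $0\le t\le T_{n+1}$.

For every $r'\ge0$ we have $\sum_n\|\varphi_{K_n}\|_{\cH^{r'}}\lesssim_{r'}K_0^{-1}$. Thus $f_n$ converges in every $\cH^{r'}$ to some $u_0\in\cH^\infty$. If $K_0$ is large, then $\|u_0-f\|_{\cH^r}<\eta$.

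Let $t\ge t_0:=T_1$, and choose $j$ with $T_j\le t\le T_{j+1}$. We apply \eqref{glue} at the steps $j,j+1,\dots,n$, and use \eqref{each} at step $j$. This gives
\[
\|P_j\Phi_tf_n\|_{L^2}^2\ge4c^2K_j^{-28}-\sum_{l\ge j}K_l^{-30}\ge c^2K_j^{-28}
\]
for $K_0$ large. Letting $n\to\infty$ and using Proposition \ref{gwp}, we find $\|P_ju(t)\|_{L^2}\ge cK_j^{-14}$.

Finally, $K_j\le(t/2)^{1/89}\le2K_j$. Hence $K_j^{-14}\ge t^{-14/89}$ and $\sqrt{K_j}/3\ge t^{1/178}/5$. For every $s\ge0$ we conclude that
\[
\|u(t)\|_{H^s}\ge\big(\sqrt{K_j}/3\big)^s\,\|P_ju(t)\|_{L^2}\ge c\,5^{-s}\,t^{\frac{s-28}{178}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
For $n\ge1$, let $\mathcal O_n$ be the set of $u_0\in\cH^s$ such that $\|\Phi_tu_0\|_{H^s}>nt^\gamma$ for some $t\ge n$. The map $\Phi_t$ is continuous from $\cH^s$ to $L^2$, and the $H^s$ norm is lower semicontinuous on $L^2$. So $\mathcal O_n$ is open. It is dense by Theorem \ref{main}, since $\cH^\infty$ is dense in $\cH^s$. By Baire's theorem, $\bigcap_n\mathcal O_n$ is a dense $G_\delta$ set, and each of its elements has the stated property.
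\end{proof}

\end{document}
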